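\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\calclayout
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Uniform weighted estimates]{Uniform weighted estimates for the bilinear Hilbert transforms in the full range}
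\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bilinear Hilbert transforms $B_\alpha$ map $L^{p_1}\times L^{p_2}$ to $L^p$ for all $1<p_1,p_2<\infty$, with a constant independent of the slope $\alpha$ as long as $\alpha$ stays away from $1$. Uniform estimates were known only for $p>2/3$. We also prove a uniform sparse bound in the optimal open range, and a uniform Coifman--Fefferman inequality for reverse H\"older weights. All three follow from an estimate for the triangular Hilbert transform of functions of two variables that are small on average along parallel lines.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

The bilinear Hilbert transforms are the operators
\[ B_\alpha(f,g)(x)=\mathrm{p.v.}\int_\R f(x-t)g(x-\alpha t)\,\frac{dt}{t},\qquad \alpha\in\R. \]
Calder\'on introduced them in order to write his first commutator as an average over $\alpha$. For that purpose one needs estimates whose constants do not blow up as $\alpha$ approaches a degenerate value, such as $\alpha=0$.

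Let $1/p=1/p_1+1/p_2$. Lacey and Thiele~\cite{LT1,LT2} proved that each nondegenerate $B_\alpha$ maps $L^{p_1}\times L^{p_2}$ to $L^p$ if $1<p_1,p_2<\infty$ and $p>2/3$. The first uniform estimate is due to Thiele~\cite{Th}. It was extended by Grafakos and Li~\cite{GL}, by Li~\cite{Li} down to $p>2/3$, and by Uraltsev and Warchalski~\cite{UW} to the whole Banach range; see~\cite{OT} for a Walsh model. The value $2/3$ is the limit of the wave packet method, because the larger class of multipliers to which that method applies contains operators that are unbounded for $p<2/3$ (see~\cite[Section~1]{CDO}). For fixed $\alpha$, Hu~\cite{Hu} recently obtained weak type bounds at $p=2/3$, and Alves and Grafakos~\cite{AG} showed that restricted weak type fails at $(1,1,1/2)$.

Our first theorem gives uniform bounds in the whole open range.

\begin{theorem}\label{thm:uniform}
Let $1<p_1,p_2<\infty$, $1/p=1/p_1+1/p_2$ and $c>0$. There is a constant $C=C(p_1,p_2,c)$ such that for all $f,g\in C_c^\infty$,
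\[ \sup_{|\alpha-1|\geq c}\|B_\alpha(f,g)\|_{L^p}\leq C\|f\|_{L^{p_1}}\|g\|_{L^{p_2}}. \]
\end{theorem}

For $p\leq1$ the restriction on $\alpha$ is necessary, since $B_1(f,g)$ is a multiple of the Hilbert transform of $fg$.

We reach the exponents $p\leq 1$ through weights. Recall that $w\in RH_s$, $1<s\leq\infty$, if $\av{w}_{s,I}\lesssim\av{w}_I$ for all intervals $I$. Here $\av{f}_{s,I}$ is the $L^s$ average of $|f|$ on $I$, and $\av{f}_I=\av f_{1,I}$. Moen~\cite{Moen} proved that for $0<p\le1$ and $w\in RH_{(1/p)'}$, the bilinear fractional integral is controlled in $L^p(w)$ by a maximal operator built from products of averages. Anderson, Cruz-Uribe and Moen~\cite{ACM} showed that this follows by extrapolation from the case $p=1$. We prove the analog for the singular operators. Let
\[ \M_r(f,g)(x)=\sup_{I\ni x}\av{f}_{r,I}\av{g}_{r,I}. \]

\begin{theorem}\label{thm:CF}
Let $r>1$, $c>0$, $0<p\leq1$ and $w\in RH_{(1/p)'}$. Then for all $f,g\in C_c^\infty$,
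\[ \sup_{|\alpha-1|\geq c}\|B_\alpha(f,g)\|_{L^p(w)}\lesssim\|\M_r(f,g)\|_{L^p(w)}. \]
\end{theorem}

The case $p=1$ comes from a sparse bound. A family $\mathcal S$ of intervals is sparse if there are disjoint sets $E_I\subset I$ with $|E_I|\geq|I|/40$.

\begin{theorem}\label{thm:sparse}
Let $1<r_1,r_2,r_3<\infty$ with $1/r_2+1/r_3<1$, and let $c>0$. Given $-1\leq\alpha\leq1-c$, $f_1,f_2\in C_c^\infty$ and $f_3\in L_c^\infty$, there is a sparse family $\mathcal S$ such that
\[ \Big|\int_\R B_\alpha(f_1,f_2)f_3\,dx\Big|\leq C\sum_{I\in\mathcal S}|I|\prod_{j=1}^3\av{f_j}_{r_j,I}, \]
where $C$ depends only on $r_1,r_2,r_3$ and $c$.
\end{theorem}

The condition $1/r_2+1/r_3\leq1$ is already necessary when $\alpha=0$: take $f_2=f_3$ to be the indicator of a short interval. The sparse bound of Culiuc, Di Plinio and Ou~\cite{CDO} requires $\sum_j1/\min(r_j,2)<2$, and it is not uniform in $\alpha$.

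\medskip

Our main result concerns the triangular Hilbert form
\[ \mathrm{p.v.}\iiint F(x,y)G(y,z)H(z,x)\,\frac{dx\,dy\,dz}{x+y+z}. \]
This form contains every $B_\alpha$, and also the Carleson operator (see~\cite{KTZ}). Its boundedness on $L^3\times L^3\times L^3$ was proved only recently~\cite{OA1,OA2}. Let $h=\one_{(0,1/2)}-\one_{(-1/2,0)}$. For $k\in\Z$, $\ell=2^{-k}$ and $x_0+y_0+z_0=0$, define
\begin{multline*}
\tau_k(F,G,H)(x_0,y_0)=\frac1{\ell^3}\iiint F(x,y)G(y,z)H(z,x)\\ \times h\Big(\frac{x-x_0}\ell\Big)h\Big(\frac{y-y_0}\ell\Big)h\Big(\frac{z-z_0}\ell\Big)\,dx\,dy\,dz .
\end{multline*}
The triangular form is an average of dilates of $\sum_k\iint\tau_k$; see Section~\ref{section:applications}. Let $\D_k$ denote the dyadic intervals, or squares, of side $2^{-k}$.

\begin{theorem}\label{thm:triangle}
Let $F,G,H$ be measurable functions bounded by $1$ and supported in $[-R_0,R_0]^2$. Let $U_0\supset\dots\supset U_n$ and $V_0\supset\dots\supset V_n$, where $U_k$ and $V_k$ are unions of squares in $\D_k$. Let $0<\delta_1,\delta_2\leq1$. Suppose that for $I,J,K\in\D_k$ and $y\in J$,
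\[ \av{F(\cdot,y)}_I\leq\delta_1\ \text{ if } I\times J\subset U_k,\qquad \av{G(y,\cdot)}_K\leq\delta_2\ \text{ if } J\times K\subset V_k. \]
Then for every $\epsilon>0$,
\[ \sum_{k=0}^n\big\|\tau_k(F\one_{U_k},G\one_{V_k},H)\big\|_{L^1(\R^2)}\leq C(\epsilon,R_0)(\delta_1\delta_2)^{1-\epsilon}. \]
\end{theorem}

A single term is trivially $O(\delta_1\delta_2)$, so the theorem says that all scales together cost little more than one scale. No translation invariance is assumed, and this is the source of the uniformity in $\alpha$.

The proof has three parts. First, we bound the triangular form by Schatten norms. The idea of using convex trace functions of Gram matrices, together with a mixed trace inequality, comes from~\cite{OA1,OA2}; the telescoping goes back to Kova\v c~\cite{Kov}. We need an asymmetric version, for kernels that vary with the scale, and we prove it from the beginning.

Second, we split $F$ and $G$ into pieces that have no unusually dense rectangles. Such pieces have small Schatten $4$-norm. This notion of spreadness, and the density increment behind it, are due to Kelley and Meka~\cite{KM} and to Kelley, Lovett and Meka~\cite{KLM}. We combine the scales by a Rademacher--Menshov argument; a related one is used in~\cite{OA3}.

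Third, we must control the points that pass from one piece to another. Different rows and columns can do this at unrelated scales, and this does happen when $\alpha$ degenerates. We handle it with the weak regularity method of Frieze and Kannan~\cite{FK} and an entropy stopping time.

These three steps occupy Sections~\ref{section:schatten}, \ref{section:spread} and~\ref{section:frozen}. We prove Theorem~\ref{thm:triangle} in Section~\ref{section:proof}. In Section~\ref{section:applications} we deduce Theorems~\ref{thm:uniform}--\ref{thm:sparse}, and give applications to multiple weights and to rough bilinear operators.

We write $A\lesssim B$ if $A\leq CB$. The constant may depend on the exponents and on $\epsilon$, $R_0$ and $c$, but never on $\alpha$, $n$, $\delta_1$ or $\delta_2$. In weighted inequalities it may also depend on the weights.

\section{Schatten norms and the triangular form}\label{section:schatten}

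\subsection*{Preliminaries about dyadic squares}
A \emph{kernel} is a bounded, real, compactly supported measurable function on $\R^2$. A \emph{sequence} $F=(F_k)_{k\in\Z}$ of kernels has only finitely many nonzero terms. For three sequences we put
\[ \LL(F,G,H)=\sum_k\|\tau_k(F_k,G_k,H_k)\|_{L^1(\R^2)}. \]
This quantity is subadditive in each argument. It is symmetric under permutations of $x,y,z$, so every result below has permuted versions.

We say that $F$ \emph{changes} on $S\in\D_k$ if $F_k\neq F_{k-1}$ on $S$, and we let $\sw(F)$ be the total area of all such squares. For $S=I\times J$, let $\|F_k\|_{q,S}$ be the Schatten $q$-norm of the operator with kernel $F_k$ from $L^2(J,dy/|J|)$ to $L^2(I,dx/|I|)$. The case $q=\infty$ is the operator norm. A \emph{row} of a square is a segment on which $y$ is constant. A \emph{column} of $I\times J$ is a segment on which $x$ is constant.

A family of dyadic squares is \emph{$N$-packed} if its members inside any dyadic square $R$ have total area at most $N|R|$. A \emph{tree} with top $T$ is a finite family $\T$ of dyadic subsquares of $T$ that is closed under taking ancestors inside $T$. We write $\T_k=\T\cap\D_k$, and we define trees of intervals in the same way.

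Three dyadic intervals $I,J,K$ of length $\ell$ \emph{interact} if $\dist(0,I+J+K)\leq2\ell$. We then also say that the squares $I\times J$, $J\times K$ and $K\times I$ interact. If three intervals interact, then so do their parents. For $S=I\times J$, the union $K^*(S)$ of the intervals $K$ that interact with $I$ and $J$ has length $O(\ell)$.

Only interacting triples contribute to $\tau_k$. So if $F_k$ is supported in $\bigcup\T_k$, we may replace $G_k$ and $H_k$ by zero off the squares that interact with $\T_k$. We call this \emph{cutting to the tree}. The sets so obtained decrease from the top scale on. Hence their indicators change on squares of total area $O(|T|)$.

Finally, the weak $(1,1)$ inequality for the Hardy--Littlewood maximal operator $M$ gives, for $0\leq\phi\leq1$ and $0<\zeta\leq1/2$,
\begin{equation}\label{eqn:LlogL}
\int_VM\phi\lesssim\log(1/\zeta)\int\phi+\zeta|V|.
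\end{equation}

\subsection*{Two matrix inequalities}
Let $\varphi(s)=s-\log(1+s)$. Then $\varphi'(s)=s/(1+s)$ is operator monotone. For a positive trace class operator $X$, put $\Phi(X)=\tr\varphi(X)$. The first derivative of $\Phi$ in the direction $B$ is $\tr(\varphi'(X)B)$, and the second derivative is
\[ Q_X(B)=\tr\big((1+X)^{-1}B(1+X)^{-1}B\big). \]
For self-adjoint $B$, the quantity $\tr(XBYB)$ increases with $X,Y\geq0$. So $\Phi$ is increasing and convex, and $Q_X(B)$ decreases in $X$. With $\bar X=(X_0+X_1)/2$ and $B=(X_1-X_0)/2$, define
\begin{equation}\label{eqn:gap}
\J(X_0,X_1)=\frac{\Phi(X_0)+\Phi(X_1)}2-\Phi(\bar X)=\frac12\int_{-1}^1(1-|s|)Q_{\bar X+sB}(B)\,ds.
\end{equation}
Since $Q_{X+Y}(B+C)\leq2Q_X(B)+2Q_Y(C)$, we have
\begin{equation}\label{eqn:subadd}
\J(X_0+Y_0,X_1+Y_1)\leq2\J(X_0,X_1)+2\J(Y_0,Y_1).
\end{equation}
In this section $t$ ranges over $1,2,4,\dots$.

\begin{lemma}\label{lemma:trace}
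For $i\in\Z/3\Z$, let $A_i:\mathcal H_{i+1}\to\mathcal H_i$ be a Hilbert--Schmidt contraction, let $h_i$ be a self-adjoint contraction on $\mathcal H_i$, and let $1\leq\kappa_i\leq2$. Put
\[ \Pi_i(t)=\varphi'\big(t^{2\kappa_i}A_iA_i^*+t^{2\kappa_{i-1}}A_{i-1}^*A_{i-1}\big),\qquad D_i(t)=\tr(\Pi_i(t)h_i\Pi_i(t)h_i). \]
Then
\[ |\tr(h_1A_1h_2A_2h_3A_3)|\lesssim\sum_tt^{-\kappa_1-\kappa_2-\kappa_3}\sum_iD_i(t). \]
\end{lemma}

\begin{proof}
Let $A_i^t$ be the part of the singular value decomposition of $A_i$ with singular values at most $t^{-\kappa_i}$. Then $A_i^1=A_i$, and $A_i^t\to0$ in Hilbert--Schmidt norm. The difference between the traces formed with the $A_i^t$ and with the $A_i^{2t}$ is a sum of three terms. In each term, one factor is $A_i^t-A_i^{2t}$ and the other two have the form $A_j^t$ or $A_j^{2t}$.

Multiply each factor by its own power $t^{\kappa_j}$. Up to a cyclic permutation, the term becomes $\tr(h_1C_1h_2Bh_3C_3)$, where $C_1,C_3$ are contractions and the nonzero singular values of $B$ lie in $(1/4,1]$. Let $P$ and $P'$ be the projections onto the ranges of $B$ and $B^*$. By the spectral theorem and operator monotonicity,
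\[ C_1^*C_1\leq2\Pi_2,\quad P\leq17\Pi_2,\quad C_3C_3^*\leq2\Pi_3,\quad P'\leq17\Pi_3. \]
So the term is at most $\|C_1h_2P\|_2\|P'h_3C_3\|_2\leq34(D_2D_3)^{1/2}$. Now sum over $t$.
\end{proof}

Let $w_a=a^{-1}\one_{(-a/2,a/2)}$; we call the support of a translate of $w_a$ a \emph{window}. Given a kernel $F$, let $X^{a,b}(x_0,y_0)$ be the positive operator on $L^2(\R)$ with kernel
\[ w_b(y-y_0)^{1/2}w_b(y'-y_0)^{1/2}\int F(x,y)F(x,y')w_a(x-x_0)\,dx. \]
Define $Y^{a,b}(z_0,y_0)$ in the same way from $G$, integrating in $z$. Put
\[ E^{a,b}(s)=\iint\Phi\big(X^{a,b}(x_0,y_0)+Y^{a,b}(s-x_0-y_0,y_0)\big)\,dx_0\,dy_0. \]
For $\ell=2^{-k}$, let $E_k(F,G)=E^{\ell,\ell}(0)$, and define the energy
\[ \E_k(F,G)=E_k(F,G)+4\sum_{j=k-1}^{k+1}\big(E_j(F,0)+E_j(0,G)\big). \]

\begin{lemma}\label{lemma:energy}
For $x_0+y_0+z_0=0$, let $\Pi=\varphi'(X^{\ell,\ell}(x_0,y_0)+Y^{\ell,\ell}(z_0,y_0))$, and let $\mathbf h$ be multiplication by $\operatorname{sgn}(y-y_0)$. Then
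\[ \iint\tr(\Pi\mathbf h\Pi\mathbf h)\,dx_0\,dy_0\leq8\big(\E_{k+1}(F,G)-\E_k(F,G)\big). \]
\end{lemma}

\begin{proof}
We first halve the $y$ window. Write $X^{\ell,\ell}+Y^{\ell,\ell}=T^*T$, where $T:L^2\to L^2\oplus L^2$ has as its components the kernels $F$ and $G$, multiplied by the square roots of the window weights. Then $\Phi(T^*T)=\Phi(TT^*)$. Passing to a half of the $y$ window replaces $TT^*$ by $T(1\pm\mathbf h)T^*$. We have $Q_{TT^*}(T\mathbf hT^*)=\tr(\Pi\mathbf h\Pi\mathbf h)$ and $T(1+s\mathbf h)T^*\leq2TT^*$ for $|s|\le1$. So by \eqref{eqn:gap},
\begin{equation}\label{eqn:step1}
E^{\ell,\ell}(0)+\frac18\iint\tr(\Pi\mathbf h\Pi\mathbf h)\leq\frac{E^{\ell,\ell/2}(\ell/4)+E^{\ell,\ell/2}(-\ell/4)}2 .
\end{equation}

Next we return to $s=0$. Use windows of sizes $(\ell,\ell/2)$ and a fixed $y_0$. Let $X_0,X_1$ be the operators $X$ at $x_0$ and $x_0+\ell/4$. Let $Y_0,Y_1$ be the operators $Y$ at $z_0-\ell/4$ and $z_0$. By \eqref{eqn:subadd} and convexity,
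\begin{multline*}
\frac{\Phi(X_0+Y_0)+\Phi(X_1+Y_1)}2\\ \leq\frac{\Phi(X_0+Y_1)+\Phi(X_1+Y_0)}2+2\J(X_0,X_1)+2\J(Y_0,Y_1).
\end{multline*}
Integrating, we see that the right side of \eqref{eqn:step1} is at most
\[ E^{\ell,\ell/2}(0)+2\iint\J(X_0,X_1)+2\iint\J(Y_0,Y_1). \]
Now halve the $x$ and $z$ windows, pairing the left half of each with the right half of the other. By convexity, $E^{\ell,\ell/2}(0)\leq E_{k+1}(F,G)$.

It remains to bound $\J(X_0,X_1)$. Let $Z_1,\dots,Z_8$ be the operators $X^{\ell/4,\ell/2}$ for eight consecutive $x$ windows, chosen so that $X_0$ is the mean of $Z_1,\dots,Z_4$ and $X_1$ is the mean of $Z_2,\dots,Z_5$. The mean $\bar Z$ of all eight is an operator $X^{2\ell,\ell/2}$. Subtract from $\Phi$ its tangent at $\bar Z$. This leaves a nonnegative convex function with the same $\J$, and so
\[ \J(X_0,X_1)\leq2\Big(\frac18\sum_{i=1}^8\Phi(Z_i)-\Phi(\bar Z)\Big). \]
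When $G=0$, halving either window increases $E^{a,b}$, by the convexity arguments above. Hence $\iint\J(X_0,X_1)\leq2(E_{k+2}(F,0)-E_{k-1}(F,0))$. The same holds for $G$, and the lemma follows.
\end{proof}

\subsection*{Three estimates for sequences}
Call a sequence $F$ \emph{$(q,m)$-admissible} if there is $0<\rho\leq1$ such that $\|F_k\|_{q,S}\leq\rho$ for all $k$ and $S\in\D_k$, and $\rho^2\sw(F)\leq m$.

\begin{prop}\label{prop:three}
Let $F,G,H$ be sequences of kernels.
\begin{enumerate}[\upshape(a)]
\item Let $3\leq q<4$. If $F$ and $G$ are $(q,m)$-admissible and $H$ is $(2,m)$-admissible, then $\LL(F,G,H)\lesssim m$.
\item Suppose that all the kernels are bounded by $1$, that $\sum_k\|F_k-F_{k-1}\|_1\leq m$, and that the same sum for $G$ and for $H$ is at most $m$. If $|F_k|$ has average at most $\xi\leq1$ on every row and column of every $S\in\D_k$, then $\LL(F,G,H)\lesssim\xi^{1/4}m$.
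\item Suppose that all the kernels are bounded by $1$, and that for $S\in\D_k$,
\[ \|F_k\|_{2,S}^2\leq a,\qquad\|G_k\|_{2,S}^2\leq a,\qquad\|H_k\|_{\infty,S}\leq\sigma\leq1. \]
Suppose that $\sw(H)\leq m$. Suppose also that the rows of squares in $\D_k$ on which $F_k\neq F_{k-1}$ or $G_k\neq G_{k-1}$ have total area, summed over $k$, at most $am$. Then $\LL(F,G,H)\lesssim\sigma^{1/3}am$.
\end{enumerate}
\end{prop}

\begin{proof}
At each point, $\tau_k$ is a trace as in Lemma~\ref{lemma:trace}, on the $L^2$ spaces of three windows with normalized measure. Suppose that the local operator norms are $O(1)$; after dividing by a constant we may treat them as at most $1$. Apply Lemma~\ref{lemma:trace}, and then Lemma~\ref{lemma:energy} in each of the three variables to the kernels $t^{\kappa_1}F_k$, $t^{\kappa_2}G_k$, $t^{\kappa_3}H_k$. Summation by parts gives
\[ \sum_k\big(\E_{k+1}(F_k,G_k)-\E_k(F_k,G_k)\big)=\sum_k\big(\E_k(F_{k-1},G_{k-1})-\E_k(F_k,G_k)\big). \]
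So $\LL$ is controlled by the amounts by which the energies drop when the kernels of index $k-1$ are replaced by those of index $k$, summed over $k$ and, with weight $t^{-\kappa_1-\kappa_2-\kappa_3}$, over $t$.

Each energy is a combination of integrals of $\Phi(X+Y)$. Here $X$ and $Y$ are Gram operators of the kernels, or zero, on windows of size comparable to $2^{-k}$. Our hypotheses pass from dyadic squares to these windows with the loss of a constant. A change on a square $S$ affects only a set of points $(x_0,y_0)$ of measure $O(|S|)$.

\smallskip
(a) Take $\kappa=(1,1,q/2)$ and replace one kernel at a time. If $X$ is replaced by $X'\geq0$, then
\begin{equation}\label{eqn:drop}
\Phi(X+Y)-\Phi(X'+Y)\leq\Phi(X+Y)-\Phi(Y)\leq\tr(\varphi'(X+Y)X).
\end{equation}
If $X$ comes from $H$, this is at most $\tr X\lesssim t^q\rho^2$.

Suppose that $X$ comes from $F$ or $G$, and let $s=(q/2)'$. Since $s\geq q/2$, we have $\varphi'(\lambda)^s\leq\min(\lambda,\lambda^{q/2})$. By Weyl's inequalities for the eigenvalues of a sum, $\tr\varphi'(X+Y)^s\lesssim t^q$. Also $\|X\|_{q/2}\lesssim t^2\rho^2$. By H\"older's inequality, \eqref{eqn:drop} is again $O(t^q\rho^2)$.

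The total drop is therefore $O(t^qm)$, and $\sum_tt^{q-2-q/2}<\infty$.

\smallskip
In (b) and (c) take $\kappa=(1,1,1)$ and sum over $t$ first. This replaces $\Phi$ by the increasing convex function $\Psi(X)=\tr\psi(X)$, where
\[ \psi(s)=\sum_tt^{-3}\varphi(t^2s),\qquad 0\leq\psi'(s)\lesssim\min(1,s^{1/2}). \]

(b) Apply this to $\xi^{-1/4}F$, $G$ and $H$; the operator norms are $O(1)$ by Schur's test. Write $X+Y=T^*T$ and $X=A^*A$, and replace $A$ by $A'$. By convexity, $\Psi$ drops by at most $2\av{A-A',A\psi'(T^*T)}$, where the pairing is the Hilbert--Schmidt one.

Since $\psi'(T^*T)^2\lesssim T^*T$, we can write $\psi'(T^*T)=CT$ with $\|C\|\lesssim1$. Hence the kernel of $A\psi'(T^*T)$ at $(u,v)$ is $O(\|A(u,\cdot)\|_2\|T(\cdot,v)\|_2)$. The second norm is $O(1)$. The first is $O(1)$ if $A$ comes from $G$ or $H$, and $O(\xi^{1/4})$ if it comes from $\xi^{-1/4}F$. So in every case the drop is bounded by a multiple of the average on the window of $|F_k-F_{k-1}|$, or of the same difference for $G$ or $H$. The total is $O(m)$.

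\smallskip
(c) Apply it to $a^{-1/2}F$, $a^{-1/2}G$ and $\sigma^{-1/3}H$. All three have local Schatten $3$-norms $O(1)$. As in \eqref{eqn:drop}, a change of $H$ costs at most $\|\psi'(X+Y)\|_3\|X\|_{3/2}\lesssim1$.

In the energies at $x$ and $z$, the Gram operator of $F$ or $G$ is an integral in $y$ of positive rank one operators. The same is true of $TT^*$ in the energy at $y$. Remove the values of $y$ at which $F$ or $G$ changes in the window, and then put them back with their new values. The second step does not decrease $\Psi$. Since $\psi'\lesssim1$, the first step costs $O(a^{-1})$ times the proportion of such $y$. After integration the total is again $O(m)$.
\end{proof}

\section{Spread kernels}\label{section:spread}

Let $0<d,\eta\leq1$. A kernel with values in $[0,1]$ is \emph{$(d,\eta)$-spread} on a square $S$ if
\[ \int_{X\times Y}F\leq d|X||Y|+\eta|S|\qquad\text{for all measurable }X\times Y\subset S. \]
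This property passes to smaller nonnegative kernels. If $S$ is partitioned into squares on each of which $F$ is $(d,\eta)$-spread, then $F$ is $(d,\eta)$-spread on $S$. Fix $0<\theta\leq1/3$, and let $q=4/(1+\theta)$.

\begin{lemma}\label{lemma:spread}
If $F$ is $(d,\eta)$-spread on $S$, then $\|F\|_{q,S}^2\lesssim d^{-\theta}(d\av F_S+\eta^{1/2})$.
\end{lemma}

\begin{proof}
We may take $S$ to be the unit square; let $a=\av F_S$. By the layer cake formula, $\iint F(x,y)u(x)v(y)\leq d\int u\int v+\eta$ whenever $0\leq u,v\leq1$. Let $u_0(x)=\int F(x,y)\,dy$ and $v_0(y)=\int F(x,y)\,dx$. Using this inequality twice,
\begin{align*}
\|F\|_{4,S}^4&=\iint F(x',y')\iint F(x,y)F(x,y')F(x',y)\,dx\,dy\,dx'\,dy'\\
&\leq\iint F(x',y')\big(d\,u_0(x')v_0(y')+\eta\big)\,dx'\,dy'\leq d^2a^2+2\eta.
\end{align*}
Now interpolate with $\|F\|_{2,S}^2\leq a\leq d^{-1}(da+\eta^{1/2})$.
\end{proof}

The next lemma is our Rademacher--Menshov decomposition.

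\begin{lemma}\label{lemma:RM}
Let $F$ be a sequence with values in $[0,1]$ that vanishes for $k<k_0$ and decreases for $k\geq k_0$. Suppose that it is supported in a union $V$ of squares from $\D_{k_0}$, and that $\sw(F)\lesssim N|V|$ with $N\geq2$. Suppose that on each $S\in\D_k$ the kernel $F_k$ is $(d,\eta)$-spread and $\av{F_k}_S\leq a$, where $\eta^{1/2}\leq da/N$. Then $F$ is a sum of $O(\log N)$ sequences, each of which is $Cd^{-\theta/2}(da)^{1/2}$ times a $(q,C|V|)$-admissible sequence.
\end{lemma}

\begin{proof}
Fix $l_0$ with $N\leq2^{l_0}<2N$. For $S\in\D_k$, $k>k_0$, let $\Delta_S=(F_{k-1}-F_k)\one_S$. Let $\gamma_S$ be the least nonnegative multiple of $2^{-l_0}$ such that $\int\Delta_S\leq a\gamma_S|S|$. Put $\gamma_S=0$ for $S\in\D_{k_0}$. Then $\sum_S\gamma_S|S|\lesssim|V|$.

Let $\Theta(S)=\sum_{S'\supseteq S}\gamma_{S'}$ and $\mathcal I_S=(\Theta(S)-\gamma_S,\Theta(S)]$. For $s\geq0$, define
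\[ F^s=\sum_{\gamma_S>0}\frac{|\mathcal I_S\cap(s,\infty)|}{\gamma_S}\,\Delta_S. \]
On $S\in\D_k$ we have $F_k=F^{\Theta(S)}$. The intervals $\mathcal I_{S'}$ of the squares $S'$ containing a given point are disjoint. So if $\Theta(S)\leq s<s'$, then on $S$,
\[ 0\leq F^s-F^{s'}\leq F_k,\qquad\av{F^s-F^{s'}}_S\leq a(s'-s). \]

Let $s_l=s_l(S)$ be the least multiple of $2^{-l}$ that is at least $\Theta(S)$. Then $s_{l_0}=\Theta(S)$, and on $S$,
\[ F_k=F^{s_0}+\sum_{l=1}^{l_0}(F^{s_l}-F^{s_{l-1}}). \]
The term of index $l\geq0$ lies between $0$ and $F_k$ and has average at most $2^{-l}a$. By Lemma~\ref{lemma:spread}, the square of its local Schatten $q$-norm is $O(d^{-\theta}da\,2^{-l})$.

This term is determined by $s_l(S)$. So after scale $k_0$ it changes on $S$ only if $s_l(S)$ differs from its value on the parent of $S$. A point lies in at most $1+2^l\sum\gamma_S$ such squares, where the sum is over the squares containing it. Hence the term has $\sw\lesssim2^l|V|$. It is therefore the required multiple of an admissible sequence, with $\rho=2^{-l/2}$.
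\end{proof}

\section{Frozen kernels}\label{section:frozen}

In this section we estimate a kernel that is a sum of pieces, each present only over a short range of scales. All squares have side between $2^{-n}$ and $1$, and lie in a fixed bounded region.

\subsection*{Preliminaries about approximation}
Given a partition into sets $\omega$, which we call \emph{cells}, its \emph{distribution} on an interval $I$ is the vector $(\av{\one_\omega}_I)_\omega$.

\begin{lemma}\label{lemma:freeze}
Let $W$ be a kernel with values in $[0,1]$ on a dyadic square, let $0<\sigma\leq1/2$, and let $B=\lceil32\sigma^{-8}\rceil$. There is an $O(\sigma^{-C})$-packed family $\mathcal F$ of subsquares, containing the initial square, with the following property. Each $R\in\mathcal F$ has a partition of each of its sides into at most $2^B$ cells, and a function $W_R$ with values in $[0,1]$ that is constant on products of cells. If $R$ is the smallest member of $\mathcal F$ containing $S$, then:
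\begin{enumerate}[\upshape(i)]
\item $\|W-W_R\|_{\infty,S}\leq\sigma$;
\item the distribution of each partition on the corresponding side of $S$ is within $\sigma/B$ in $\ell^1$ of its distribution on the side of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the approximant $W'=0$, and go through the squares from large to small. Suppose that $\|W-W'\|_{\infty,S}>\sigma$. Expanding the Schatten $4$-norm as in Lemma~\ref{lemma:spread}, we find $X\times Y\subset S$ with $|\int_{X\times Y}(W-W')|\geq\sigma^4|S|/4$. Add $\pm(\sigma^4/4)\one_{X\times Y}$ to $W'$, with the sign of this integral, and truncate to $[0,1]$. This \emph{update} lowers $\int_S(W-W')^2$ by at least $\sigma^8|S|/16$. Repeat until (i) holds on $S$. The updates are $B/2$-packed, counted with multiplicity.

If a square needs a further update when $B$ updates have already been made on it and its ancestors, reset $W'$ and the count to zero on that square. The first reset squares inside a reset square cover at most half of it. So the squares with an update or a reset are $O(B)$-packed. At every stage, $W'$ is constant on products of cells generated by at most $B$ sets in each variable.

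Between these squares the partitions are fixed, and their distributions form martingales indexed by the dyadic squares. Stop whenever one of them has moved by more than $\sigma/B$ since the last stop. Their entropies lie between $0$ and $B$. By Pinsker's inequality, a stop at $S$ accounts for a loss of at least a constant times $(\sigma/B)^2|S|$ in the integrated entropy. So these stops are $O(B^3\sigma^{-2})$-packed. Let $\mathcal F$ consist of the squares of both kinds.
\end{proof}

For a function $u$ of one variable and $\ell=2^{-k}$, put
\[ \Delta_ku(x_0)=\frac1\ell\int u(x)h\Big(\frac{x-x_0}\ell\Big)\,dx. \]

\begin{lemma}\label{lemma:square}
Let $O_k$, $k\geq k_0$, be a decreasing and eventually empty sequence, where $O_k$ is a union of intervals in $\D_k$. If $\av u_I\leq a$ for each of these intervals, then
\[ \sum_{k\ge k_0}\|\Delta_k(u\one_{O_k})\|_2^2\lesssim a^2|O_{k_0}|. \]
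\end{lemma}

\begin{proof}
Let $e_k(u)=\|u*w_{2^{-k}}\|_2^2$. Then $\|\Delta_ku\|_2^2=e_{k+1}(u)-e_k(u)$. Sum by parts, and use $e_k(u\one_{O_{k-1}})-e_k(u\one_{O_k})\lesssim a^2|O_{k-1}\setminus O_k|$.
\end{proof}

\subsection*{The estimate for short-lived pieces}
Below, an expression $\delta^{-C}$ denotes a power of $1/\delta$ whose exponent depends only on the exponents of that form in the hypotheses.

\begin{prop}\label{prop:short}
Let $0<\delta\leq1/2$ and $\delta\leq\delta_1,\delta_2\leq1$. Let $H$ and $G_0,\dots,G_n$ have values in $[0,1]$. Suppose that $G$ changes only on an $O(\delta^{-C})$-packed family, that $\sum_k\|G_k-G_{k-1}\|_1\lesssim1$, and that $G_k$ has average at most $\delta_2$ on every row of every square in $\D_k$.

Then there is an $O(\delta^{-C})$-packed family $\mathcal F_0$ of squares in the $(x,y)$ plane with the following property. Let $\B(R)$ be trees with tops $R$, no two of which have a square in common, such that $\sum_R|R|\lesssim\delta^{-C}$. Suppose that no $\B(R)$ contains a square of $\mathcal F_0$ other than its top. Let $F^R$ have values in $[0,1]$ and be supported in $R$, with $\sum_R\int F^R\lesssim\delta_1$. Put
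\[ F_k^\flat=\sum_RF^R\one_{\bigcup\B(R)_k}. \]
Then $\LL(F^\flat,G,H)\lesssim\delta_1\delta_2\log(1/\delta)+\delta^2$.
\end{prop}

\begin{proof}
Let $L=\log(1/\delta)$, $\xi=\delta^8$ and $\sigma=\delta^{120}$. Choose $\zeta=\delta^C$ so that $\zeta\sum_R|R|\lesssim1$. Apply Lemma~\ref{lemma:freeze} to $H$ on the unit squares. Apply it also to $G$, starting again at every square on which $G$ changes. Let $\mathcal F_0$ consist of all squares that interact with a square of one of the resulting families.

\medskip
\emph{Step 1: splitting the pieces.} Fix $R$. A row of a square in $\B(R)$ is \emph{active} if it is contained in a row of a square in $\B(R)$ on which $F^R$ has average greater than $\xi$. Define active columns in the same way. The maximal active rows and columns have total area at most $2\xi^{-1}\int F^R$.

Call $S\in\B(R)$ \emph{crowded} if, in $S$ or in one of its ancestors in $\B(R)$, the active rows or the active columns fill more than a proportion $\xi$. The maximal crowded squares have total area at most $2\xi^{-2}\int F^R$.

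On an uncrowded square, let $\chi$ and $\chi'$ be the indicators of its active rows and columns, and write
\[ F^R=F^R\big((1-\chi)(1-\chi')-\chi\chi'\big)+F^R\chi+F^R\chi'. \]
The first term has row and column averages at most $2\xi$. Its value at a given point changes $O(1)$ times as the scale varies. By Proposition~\ref{prop:three}(b), these terms, summed over $R$, contribute $O(\xi^{1/4})=O(\delta^2)$.

On crowded squares we now declare every row to be active. What remains of $F^R$ is a \emph{row part} and a \emph{column part}. The row part is $F^R$ on the active rows of the tree $\B(R)$. The column part is $F^R$ on the active columns of the tree of uncrowded squares. In either case let $A$ be the union of the active segments, so that $|A|\lesssim\xi^{-2}\int F^R$. We will show that each part contributes at most a constant times
\begin{equation}\label{eqn:part}
\delta_2L\int F^R+\sigma^{1/6}\big(L|A|+\zeta|R|\big).
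\end{equation}
Since $\sigma^{1/6}\xi^{-2}=\delta^4$, the proposition follows by summing over $R$.

\medskip
\emph{Step 2: the approximation.} Consider the row part, and write $R=I_0\times J_0$. By linearity we may restrict $z$ to one of the $O(1)$ intervals $K_0$ that interact with $I_0$ and $J_0$. Let $\T$ be the tree of those $I\times J\in\B(R)$ for which $I$ and $J$ interact with some $K\subset K_0$; the other squares contribute nothing.

For such a triple, neither $J\times K$ nor $K\times I$, nor any of their ancestors smaller than $R$, belongs to a family from Lemma~\ref{lemma:freeze}, unless $I\times J=R$. So on all these squares $G_k$ agrees with one kernel $G$, and the approximant of $H$ is one function
\[ H'(z,x)=\sum_\omega\one_\omega(x)\gamma_\omega(z),\qquad0\leq\gamma_\omega\leq1. \]
Moreover, the distributions of the cells on any two of the intervals $I$ differ by at most $2\sigma/B$. We estimate the terms with $H'$ and $H-H'$ separately.

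\medskip
\emph{Step 3: the term with $H'$.} Fix $y$ and a maximal active row $I_1\times\{y\}$. Let $\mathcal I$ be the tree of intervals $I\subset I_1$ for which $I\times\{y\}$ is a row of a square in $\T$. Let $u_\omega=F^R(\cdot,y)\one_\omega\one_{I_1}$ and $v_\omega=\gamma_\omega G(y,\cdot)$. Moving the absolute value inside the integral in $y$, we see that we must estimate, and then integrate in $y$, the quantity
\begin{equation}\label{eqn:fiber}
\sum_\omega\sum_k2^k\iint_{|y_0-y|\leq2^{-k-1}}\big|\Delta_k(u_\omega\one_{\bigcup\mathcal I_k})(x_0)\big|\,|\Delta_kv_\omega(-x_0-y_0)|\,dx_0\,dy_0 .
\end{equation}

For each $\omega$, divide $\mathcal I$ into subtrees by stopping when the average of $u_\omega$ more than doubles. In a subtree with top $T$, cut $v_\omega$ to the intervals $K\subset K_0$ that interact with the corresponding squares. On these intervals $\av{v_\omega}_K\lesssim\delta_2$. By the Cauchy--Schwarz inequality and Lemma~\ref{lemma:square}, the subtree contributes $O(\delta_2\av{u_\omega}_T|T|)$. The tops are sparse. So \eqref{eqn:fiber} is $O(\delta_2\sum_\omega\int_{I_1}u_\omega^*)$, where $u_\omega^*$ is the maximal function over $\mathcal I$.

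Partition $I_1$ into the members of $\mathcal I$ that have no child in $\mathcal I$, and the intervals outside $\mathcal I$ whose sibling is in $\mathcal I$. On an interval $I$ of this partition, put $e_\omega=\av{\one_\omega}_I-\av{\one_\omega}_{I_1}$. Then $\sum_\omega|e_\omega|\leq6\sigma/B$.

Let $\pi_\omega=\av{\one_\omega}_{I_1}+2^{-B}$, so that $\sum_\omega\pi_\omega\leq2$. We always have $|\{u_\omega^*>\lambda\}|\leq\lambda^{-1}\int u_\omega$. If $\lambda>2\pi_\omega$, then an interval of $\mathcal I$ with $\av{u_\omega}_I>\lambda$ satisfies $\int_Ie_\omega>\lambda|I|/2$, and so $|\{u_\omega^*>\lambda\}|\leq2\lambda^{-1}\int|e_\omega|$. Split the range $0<\lambda\leq1$ at $\sigma\pi_\omega$ and $2\pi_\omega$. This gives
\[ \int_{I_1}u_\omega^*\lesssim\sigma\pi_\omega|I_1|+L\int u_\omega+B\int|e_\omega|. \]
Sum over $\omega$ and $I_1$, and integrate in $y$. The term with $H'$ is $O(\delta_2L\int F^R+\sigma|A|)$.

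\medskip
\emph{Step 4: the term with $H-H'$.} Let $a(S)=\av{\one_A}_S+\zeta$. Divide $\T$ into subtrees by stopping when $a$ more than doubles, and fix a subtree with top $T$. Restrict the row part to it, and cut $H-H'$ to it. Keep $G$ only on the rows $\{y\}\times K$ for which $K$ interacts with $I$ and $J$, where $I\times\{y\}$ is an active row of a square $I\times J$ in the subtree. This does not alter $\tau_k$.

The squares of the local Hilbert--Schmidt norms of the row part and of $G$ are now $O(a(T))$. Fix $y$ and a maximal active row $I_1\times\{y\}$ of the subtree. The sets that it contributes to the two supports decrease from the scale of $I_1$ on. So they change on intervals of total length $O(|I_1|)$. Hence the rows that change have total area $O(|A\cap T|)=O(a(T)|T|)$.

We have $\|H-H'\|_{\infty,S}\lesssim\sigma^{1/2}$ on the squares $S$ that remain. By Proposition~\ref{prop:three}(c), the subtree contributes $O(\sigma^{1/6}a(T)|T|)$. The tops are sparse, so \eqref{eqn:LlogL} gives $\sum_Ta(T)|T|\lesssim L|A|+\zeta|R|$. This proves \eqref{eqn:part} for the row part.

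\medskip
\emph{Step 5: the column part.} Exchange the roles of $x$ and $y$, and of $G$ and $H$. Now it is $G$ that we approximate, by $G'(y,z)=\sum_\omega\one_\omega(y)\gamma_\omega(z)$, and $v_\omega=\gamma_\omega H(\cdot,x)$. The only point to check is that $\av{v_\omega}_K\lesssim\delta_2$.

The rows of $G$ in $J_0\times K_0$ have average at most $\delta_2$. By Lemma~\ref{lemma:freeze}(i) and Chebyshev's inequality, the cells with $\av{\gamma_\omega}_{K_0}>\delta_2+\sigma^{1/2}$ fill at most a proportion $\sigma$ of $J_0$. By (ii), they fill at most a proportion $3\sigma$ of every interval $J$ that occurs. Replace $\gamma_\omega$ by zero for these cells. Then we still have $\|G-G'\|_{\infty,S}\lesssim\sigma^{1/2}$. By (ii) in the variable $z$, every $\gamma_\omega$ now satisfies
\[ \av{\gamma_\omega}_K\leq\delta_2+\sigma^{1/2}+2\sigma\lesssim\delta_2 \]
on every interval $K$ that occurs. So Steps 3 and 4 apply without change.
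\end{proof}

\section{Proof of Theorem~\ref{thm:triangle}}\label{section:proof}

We may assume that $F,G,H$ take values in $[0,1]$, that $U_0$ and $V_0$ lie in a bounded region depending only on $R_0$, and that $\epsilon\leq1$. Put $F_k=F\one_{U_k}$ and $G_k=G\one_{V_k}$ for $0\le k\le n$, and $U_{n+1}=V_{n+1}=\emptyset$. Let
\[ \delta=\delta_1\delta_2/2,\qquad L=\log(1/\delta),\qquad\theta=\epsilon/3. \]
Fix an integer $m>3/\epsilon$, and for $0\leq j\leq m$ let
\[ d_j=\delta_1^{1-j/m},\qquad d_j'=\delta_2^{1-j/m}. \]

\subsection*{The decomposition}
Let $\mathcal F_0$ be given by Proposition~\ref{prop:short}. Call the following squares \emph{events}:
\begin{itemize}
\item the unit squares of $U_0$;
\item the squares of $\mathcal F_0\cap\D_k$ that are contained in $U_k$;
\item the squares of $\D_k$ that are contained in $U_{k-1}\setminus U_k$, which we call \emph{terminal}.
\end{itemize}
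The events are $O(\delta^{-C})$-packed. Every event that is not terminal is partitioned by the maximal events strictly inside it.

Fix thresholds $\eta_0,\dots,\eta_m\in(0,1)$, to be chosen below. We attach labels to the points of $U_0$. Each label $\mu$ has a level $j<m$, a square $S_\mu\in\D_{k_\mu}$, a product set $X_\mu\times Y_\mu\subset S_\mu$, and a set $E_\mu\subset X_\mu\times Y_\mu$ of points that receive it. At the start, each unit square of $U_0$ has one label of level $0$, with $E_\mu=X_\mu\times Y_\mu=S_\mu$.

Go through the events $R$ from large to small, and at each event go through the levels $j$ in increasing order. Let $E$ be the set of points of $R$ that currently carry a given label of level $j$. If $F\one_E$ is not $(d_{j+1},\eta_{j+1})$-spread on $R$, choose a set $X\times Y$ that violates the definition. Give the points of $E\cap(X\times Y)$ a new label $\nu$ of level $j+1$, with $S_\nu=R$ and $X_\nu\times Y_\nu=X\times Y$. Then
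\[ \int_{E_\nu}F>d_{j+1}|X_\nu||Y_\nu|+\eta_{j+1}|S_\nu|. \]
Repeat until every label is spread on $R$. The process stops, since each step removes mass at least $\eta_{j+1}|R|$. No label of level $m$ is created, since $d_m=1$.

The sets $E_\mu$ of a given level $j$ are disjoint. Hence
\begin{equation}\label{eqn:packing}
\sum_{\mu\text{ of level }j}d_j|X_\mu||Y_\mu|\lesssim\delta_1,\qquad\text{and the }S_\mu\text{ of level }j\text{ are }\eta_j^{-1}\text{-packed},
\end{equation}
where squares are counted with multiplicity.

Given a point of $U_k$, let $R^-$ be the smallest event containing its square in $\D_k$, and let $R^+$ be the next smaller event containing the point. Let $F_{\mu,k}$ be $F$ restricted to the points of $U_k$ that carry the label $\mu$ both after $R^-$ is processed and after $R^+$ is processed. Let $F_k^\flat$ be $F$ restricted to the points of $U_k$ whose labels at these two times differ. Then
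\[ F_k=F_k^\flat+\sum_\mu F_{\mu,k}. \]
The sequence $F_\mu$ vanishes for $k<k_\mu$, decreases for $k\geq k_\mu$, and changes only on events. If $\mu$ has level $j$, then $F_{\mu,k}$ is $(d_{j+1},\eta_{j+1})$-spread on each $R^+$, and therefore on each square in $\D_k$.

The sequence $F^\flat$ has the form in Proposition~\ref{prop:short}. The tops are the events $R$ that are not terminal, and $\B(R)$ consists of the squares whose smallest enclosing event is $R$. A point changes its label at most $m$ times, so $\sum_R\int F^R\lesssim\delta_1$. Therefore $\LL(F^\flat,G,H)\lesssim\delta_1\delta_2L$.

Fix $j$, and let $F^{(j)}$ be the sum of the $F_\mu$ of level $j$. It changes only on events, its value at a point changes at most twice, and $F_k^{(j)}\leq F_k$. So Proposition~\ref{prop:short} applies with $F^{(j)}$ in place of $G$, after exchanging $x$ and $z$. Use the resulting family to decompose $G$ in the same way, with densities $d_{j'}'$ and thresholds $\eta_{j'}'$. We get labels $\nu$, with product sets $Y_\nu\times Z_\nu\subset S_\nu$, and a sequence $G^\flat$ with $\LL(F^{(j)},G^\flat,H)\lesssim\delta_1\delta_2L$.

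The packing constants of all these families of events do not depend on the thresholds. Choose $\zeta_0=\delta^C\leq\delta$ so that every one of them is $O(\zeta_0^{-1})$-packed. Let $\zeta_i=\zeta_0^{100^i}$, and take
\[ \eta_j=\zeta_{jm},\qquad\eta_{j'}'=\zeta_{jm+j'}. \]
It remains to estimate $\sum_{\mu,\nu}\LL(F_\mu,G_\nu,H)$, where $\mu$ has level $j$ and $\nu$ has level $j'$. Put
\[ i=jm+j',\qquad\zeta=\zeta_i^{10},\qquad d=d_{j+1},\qquad d'=d_{j'+1}'. \]
Then $\log(1/\zeta)\lesssim L$. Both families of squares $S_\mu$ and $S_\nu$ are $\zeta_i^{-1}$-packed. The kernels $F_{\mu,k}$ and $G_{\nu,k}$ are spread with error at most $\zeta_i^{100}$.

\subsection*{One pair of labels}
In $\LL(F_\mu,G_\nu,H)$ we may replace the three kernels by $F_\mu\one_{Y_\nu}$, $G_\nu\one_{Y_\mu}$ and $H\one_{Z_\nu\times X_\mu}$. Let $k_0=\max(k_\mu,k_\nu)$. Let $V_{\mu\nu}$ be the union of the squares in $\D_{k_0}$ that lie in $S_\mu$ and interact with a subsquare of $S_\nu$. Only the dyadic subsquares of these squares contribute. For such a subsquare $S=I\times J\in\D_k$, $k\le n$, define
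\begin{gather*}
a(S)=\frac1{|S|}\int_SF_{\mu,k}\one_{Y_\nu},\qquad b(S)=\frac1{|S|}\int_{J\times K^*(S)}G_{\nu,k}\one_{Y_\mu},\\
u(S)=\frac{|X_\mu\cap I|}{|I|},\qquad v(S)=\frac{|Z_\nu\cap K^*(S)|}{|I|}.
\end{gather*}
Divide these squares into trees, stopping when one of $a+\zeta$, $b+\zeta$, $uv+\zeta$ exceeds a large constant times its value at the top. The tops are sparse. To see this, use the weak $(1,1)$ inequality in each of the three coordinate planes, which we identify by the measure preserving maps given by $x+y+z=0$.

Fix a tree with top $T$. Restrict the first kernel to it, and cut the other two to it. The first two satisfy the hypotheses of Lemma~\ref{lemma:RM} with $N=\zeta_i^{-1}$, because $d,d'\geq\zeta_i$ and $\zeta_i^{50}\leq\zeta_i^2\zeta$. The third is $C(uv+\zeta)^{1/2}$ times a $(2,C|T|)$-admissible sequence. By Proposition~\ref{prop:three}(a), the tree contributes at most a constant times
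\[ \delta^{-\theta}L^2|T|\big(dd'(a+\zeta)(b+\zeta)(uv+\zeta)\big)^{1/2}\lesssim\delta^{-\theta}L^2|T|\big(d'av+dbu+\zeta^{1/2}\big), \]
where $a,b,u,v$ are evaluated at $T$. Let $(av)^*(x,y)$ be the largest value of $av$ on a square containing $(x,y)$, and define $(bu)^*$ similarly. Since the tops are sparse,
\begin{equation}\label{eqn:pair}
\LL(F_\mu,G_\nu,H)\lesssim\delta^{-\theta}L^2\int_{V_{\mu\nu}}\big(d'(av)^*+d(bu)^*+\zeta^{1/2}\big).
\end{equation}

\subsection*{The sum over labels}
We have $|V_{\mu\nu}|\lesssim\min(|S_\mu|,|S_\nu|)$. If $V_{\mu\nu}$ is not empty, then the smaller of the two squares lies in one of $O(1)$ squares that are determined by the larger one and have the same size as it. So by packing,
\begin{equation}\label{eqn:overlap}
\sum_{\mu,\nu}|V_{\mu\nu}|\lesssim\zeta_i^{-2},\qquad\text{and hence}\qquad\zeta^{1/2}\sum_{\mu,\nu}|V_{\mu\nu}|\lesssim\delta^3.
\end{equation}

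Next fix $\nu$, and note that $v$ does not depend on $\mu$. There are $O(L)$ powers $\lambda$ of $2$ with $\zeta/2\leq\lambda\lesssim1$. For each of them, let $\mathcal Q_\lambda$ be the family of maximal dyadic squares $T=I\times J$ with $|T|\leq|S_\nu|$ and $v(T)>\lambda$. For $T\in\D_k$, put $F_\mu^T=F_{\mu,\max(k,k_\mu)}\one_{Y_\nu}\one_T$. Then on $V_{\mu\nu}$,
\[ (av)^*\lesssim\zeta+\sum_\lambda\lambda\sum_{T\in\mathcal Q_\lambda}\one_TMF_\mu^T. \]
The sets $E_\mu$ are disjoint, so $\sum_\mu F_\mu^T\leq F_k\one_{Y_\nu}\one_T$. By the hypothesis on the rows of $F$,
\[ \lambda\sum_\mu\int F_\mu^T\leq\lambda\delta_1|I|\,|Y_\nu\cap J|\leq\delta_1|Y_\nu\cap J|\,|Z_\nu\cap K^*(T)|. \]
The right side is at most a constant times $\delta_1\int_TM\one_{Y_\nu\times Z_\nu}(y,-x-y)\,dx\,dy$. The squares $T\in\mathcal Q_\lambda$ for which it is not zero are disjoint, and they lie in a set of measure $O(|S_\nu|)$.

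Apply \eqref{eqn:LlogL} first to $MF_\mu^T$ on $T\cap V_{\mu\nu}$, and then to $M\one_{Y_\nu\times Z_\nu}$. We obtain
\[ \sum_\mu\int_{V_{\mu\nu}}(av)^*\lesssim L^3\Big(\delta_1|Y_\nu||Z_\nu|+\zeta|S_\nu|+\zeta\sum_\mu|V_{\mu\nu}|\Big). \]
Multiply by $d'=\delta_2^{-1/m}d_{j'}'$ and sum over $\nu$. By \eqref{eqn:packing} for $G$ and by \eqref{eqn:overlap},
\[ \sum_{\mu,\nu}\int_{V_{\mu\nu}}d'(av)^*\lesssim L^3\delta^{-1/m}\delta_1\delta_2. \]

For the term $(bu)^*$, fix $\mu$ and use the maximal squares $T=I\times J\subset S_\mu$ with $u(T)>\lambda$. For $T\in\D_k$, put $G_\nu^T=G_{\nu,\max(k,k_\nu)}\one_{Y_\mu}\one_{J\times K^*(T)}$. On subsquares of $T$ we have $b\lesssim MG_\nu^T(y,-x-y)$. By the hypothesis on the rows of $G$,
\[ \lambda\sum_\nu\int G_\nu^T\lesssim\delta_2|X_\mu\cap I|\,|Y_\mu\cap J|. \]
The sum of the right side over $T$ is at most $\delta_2|X_\mu||Y_\mu|$. So \eqref{eqn:LlogL}, \eqref{eqn:packing} and \eqref{eqn:overlap} give the same bound for $\sum_{\mu,\nu}\int d(bu)^*$.

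Insert these estimates in \eqref{eqn:pair}, and sum over the $m^2$ pairs of levels. We get
\[ \LL(F,G,H)\lesssim L^5\delta^{-\theta-1/m}\delta_1\delta_2\lesssim(\delta_1\delta_2)^{1-\epsilon}. \]
This proves Theorem~\ref{thm:triangle}. \qed

\section{Applications}\label{section:applications}

\subsection*{Uniform sparse bounds}
Let $-1\leq\alpha\leq1-c$. For $u\in\R$ and $\ell>0$, define
\begin{multline*}
\Lambda(u,\ell)=\frac1{\ell^3}\iiint f_1(u+(\alpha-1)x-y)\,f_2(u-\alpha y+(1-\alpha)z)\\ \times f_3(u+\alpha x+z)\,h\Big(\frac x\ell\Big)h\Big(\frac y\ell\Big)h\Big(\frac z\ell\Big)\,dx\,dy\,dz.
\end{multline*}
We recover $B_\alpha$ by averaging, as in Petermichl's representation of the Hilbert transform~\cite{Pet}. Let $\chi=h*h*h$, and let
\[ P(t)=\int f_1(u-t)f_2(u-\alpha t)f_3(u)\,du. \]
For the functions in Theorem~\ref{thm:sparse}, $P\in C_c^\infty$. Translating $u$, with $t=x+y+z$, gives
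\[ \int\Lambda(u,\ell)\,du=\int P(t)\ell^{-1}\chi(t/\ell)\,dt. \]
The function $\chi$ is odd. We have $h=-\beta'$, where $\beta(x)=(1/2-|x|)_+$, and so
\[ c_0=\int_0^\infty\chi=(\beta*\beta*\beta)''(0). \]
Since $\hat\beta\geq0$, this number is strictly negative. By dominated convergence applied to the odd part of $P$,
\begin{equation}\label{eqn:rep}
\int B_\alpha(f_1,f_2)f_3\,du=\frac1{c_0}\int_0^\infty\int\Lambda(u,\ell)\,du\,\frac{d\ell}\ell .
\end{equation}

\begin{lemma}\label{lemma:local}
Let $\mathcal I$ be a tree of intervals with top $I_0$. Suppose that $|f_j|\leq1$ and $\av{f_j}_{20I}\lesssim\delta_j\leq1$ for all $I\in\mathcal I$ and $j=1,2,3$. If $\theta_j\geq0$, $\theta_1<1$ and $\theta_2+\theta_3<1$, then
\[ \sum_{I\in\mathcal I}\int_I|\Lambda(u,|I|)|\,du\lesssim\delta_1^{\theta_1}\delta_2^{\theta_2}\delta_3^{\theta_3}|I_0|. \]
\end{lemma}

\begin{proof}
We may assume that $I_0=[0,1)$. Let
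\begin{gather*}
F(x,y)=f_1((\alpha-1)x-y),\qquad G(y,z)=f_2(-\alpha y+(1-\alpha)z),\\ H(z,x)=f_3(\alpha x+z).
\end{gather*}
If $x_0+y_0+z_0=0$, then the three linear forms take the same value $u=\alpha x_0+z_0$, and $\tau_k(F,G,H)(x_0,y_0)=\Lambda(u,2^{-k})$. Let $\Omega_k$ be the set of such points with $0\leq x_0\leq1$ and $u\in\bigcup\mathcal I_k$. The sum that we must estimate equals $\sum_k\iint_{\Omega_k}|\tau_k|$.

Let $U_k$ and $V_k$ be the unions of the squares in $\D_k$ that are within distance $2^{-k}$ of the projections of $\Omega_k$ to the $(x,y)$ and $(y,z)$ planes. These sets decrease. On $\Omega_k$ we may replace $F$ and $G$ by $F\one_{U_k}$ and $G\one_{V_k}$, and restrict $H$ to a fixed bounded set.

On a square of $U_k$ or $V_k$, the argument of $f_1$ or $f_2$ lies in $20I$ for some $I\in\mathcal I_k$. Along a row it moves with speed $1-\alpha\geq c$. So the row averages are $O(\delta_1)$ and $O(\delta_2)$, \emph{uniformly in $\alpha$}. Theorem~\ref{thm:triangle} gives the bound $(\delta_1\delta_2)^{1-\epsilon}$.

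When $x$ is fixed, the arguments of $f_1$ and $f_3$ move with speed $1$ in $y$ and $z$ respectively. So the permuted form of Theorem~\ref{thm:triangle} also gives the bound $(\delta_1\delta_3)^{1-\epsilon}$. Take a geometric mean of the two bounds, with $\epsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
By \eqref{eqn:rep}, there are $1\leq s<2$ and a finite range of $k$ such that the form is at most a constant times $\sum_k\int|\Lambda(u,s2^{-k})|\,du$. After a dilation we may assume that $s=1$.

Start with the finitely many dyadic intervals of the largest scale that contribute. Given a top $I_0$, let $A_j=\av{f_j}_{r_j,20I_0}$. The next tops are the maximal dyadic $I\subset I_0$ such that $\av{f_j}_{r_j,20I}>CA_j$ for some $j$. If $C$ is large, they cover at most half of $I_0$. So the intervals $20I_0$ form a sparse family.

Consider the tree between $I_0$ and the next tops. If some $A_j=0$, it contributes nothing. Otherwise write $f_j=A_j\sum_{l\geq0}2^lf_{j,l}$, where $|f_{j,l}|\leq1$ and, for $l\geq1$, the function $f_{j,l}$ is supported where $|f_j|>2^{l-1}A_j$. By Chebyshev's inequality, $\av{f_{j,l}}_{20I}\lesssim2^{-lr_j}$ on the tree.

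Choose $\theta_j>1/r_j$ with $\theta_1<1$ and $\theta_2+\theta_3<1$. By Lemma~\ref{lemma:local}, the tree contributes at most a constant times
\[ |I_0|A_1A_2A_3\sum_{l_1,l_2,l_3\geq0}\prod_{j=1}^32^{l_j(1-r_j\theta_j)}\lesssim|I_0|A_1A_2A_3. \qedhere \]
\end{proof}

\subsection*{Reverse H\"older weights}
We use the following case of the extrapolation theorem of Anderson, Cruz-Uribe and Moen~\cite[Theorem~1.1]{ACM}. Its inequalities are understood to hold for the pairs whose left side is finite.

\begin{theorem}\label{thm:extrap}
Let $\mathcal G$ be a family of pairs of nonnegative measurable functions. Suppose that for every $w\in RH_\infty$ and $(f,g)\in\mathcal G$, we have $\|f\|_{L^1(w)}\leq C\|g\|_{L^1(w)}$, where $C$ depends only on the $RH_\infty$ constant of $w$. Then for $0<p<1$ and $w\in RH_{(1/p)'}$, we have $\|f\|_{L^p(w)}\lesssim\|g\|_{L^p(w)}$ for all $(f,g)\in\mathcal G$.
\end{theorem}

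\begin{proof}[Proof of Theorem~\ref{thm:CF}]
Since $B_\alpha(f,g)=\pm B_{1/\alpha}(g,f)$, we may assume, after changing $c$, that $-1\leq\alpha\leq1-c$. Let $w\in RH_\infty$. Apply Theorem~\ref{thm:sparse} with $r_1=r_2=r$, $r_3>r'$ and $|f_3|\leq w$. We have $\av{f_3}_{r_3,I}\lesssim\av w_I$. Since $w\in A_\infty$, we also have $w(I)\lesssim w(E_I)$. Hence
\[ \int|B_\alpha(f,g)|w\lesssim\sum_{I\in\mathcal S}\av f_{r,I}\av g_{r,I}\,w(E_I)\leq\int\M_r(f,g)w. \]
This is the case $p=1$. For $p<1$, apply Theorem~\ref{thm:extrap} to the family of all pairs
\[ \big(\min(|B_\alpha(f,g)|,N)\one_{[-N,N]},\ \M_r(f,g)\big), \]
where $f$, $g$, $N$ and $\alpha$ all vary. Then let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $M_rf=M(|f|^r)^{1/r}$. If $p\leq1$, use Theorem~\ref{thm:CF} with $w=1$ and $r<\min(p_1,p_2)$, together with $\M_r(f,g)\leq M_rf\cdot M_rg$.

If $p>1$, again reduce to $-1\leq\alpha\leq1-c$. Since $1/p_2+1/p'<1$, we can choose exponents in Theorem~\ref{thm:sparse} with $r_1<p_1$, $r_2<p_2$ and $r_3<p'$. The sparse form is at most a constant times $\int\prod_jM_{r_j}f_j$. The result follows from H\"older's inequality and duality.
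\end{proof}

\subsection*{Multiple weights and rough kernels}
Let $w=w_1^{p/p_1}w_2^{p/p_2}$. Recall that $(w_1,w_2)\in A_{\vec P}$ if
\[ \sup_I\av w_I^{1/p}\prod_{j=1}^2\av{w_j^{1-p_j'}}_I^{1/p_j'}<\infty. \]
By \cite[Theorem~3.7 and Lemma~6.1]{LOPTT}, this implies that $\M_r$ maps $L^{p_1}(w_1)\times L^{p_2}(w_2)$ to $L^p(w)$ for some $r>1$.

The method of rotations is usually unavailable for $p<1$, because Minkowski's inequality fails there. With a uniform weighted estimate we can average at $p=1$ and extrapolate afterwards. For odd $\Omega\in L^1(S^1)$, define
\[ T_\Omega(f,g)(x)=\mathrm{p.v.}\int_{\R^2}\frac{\Omega(y/|y|)}{|y|^2}f(x-y_1)g(x-y_2)\,dy. \]

\begin{theorem}\label{thm:weights}
Let $1<p_1,p_2<\infty$ with $p\leq1$. Suppose that $(w_1,w_2)\in A_{\vec P}$ and $w\in RH_{(1/p)'}$. Then the operators $B_\alpha$, $|\alpha-1|\geq c$, are uniformly bounded from $L^{p_1}(w_1)\times L^{p_2}(w_2)$ to $L^p(w)$. The operator $T_\Omega$ is bounded between the same spaces whenever $\Omega\in L^1(S^1)$ is odd and vanishes near the line $y_1=y_2$.
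\end{theorem}

\begin{proof}
The first claim follows from Theorem~\ref{thm:CF} and the bound for $\M_r$. For the second, polar coordinates give, for $f,g\in C_c^\infty$,
\[ T_\Omega(f,g)=\frac12\int_{S^1}\Omega(e)\operatorname{sgn}(e_1)B_{e_2/e_1}(f,g)\,de. \]
On the support of $\Omega$, the slope $e_2/e_1$ stays away from $1$. By Minkowski's inequality and Theorem~\ref{thm:CF} with $p=1$, for every $v\in RH_\infty$,
\[ \|T_\Omega(f,g)\|_{L^1(v)}\lesssim\|\Omega\|_1\|\M_r(f,g)\|_{L^1(v)}. \]
Now apply Theorem~\ref{thm:extrap} and the bound for $\M_r$.
\end{proof}

\begin{remark}
Our argument gives no information at the endpoints. In particular, we do not know whether the loss $(\delta_1\delta_2)^{-\epsilon}$ in Theorem~\ref{thm:triangle} can be replaced by a power of $\log(2/\delta_1\delta_2)$.
\end{remark}

\end{document}
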